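# Recurrence and transience of a Lorentz gas with variable density in a gravitational field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Newtonian motion of a particle falling through an array of convex scatterers with finite horizon in $\mathbb R^d$, without passing to the Boltzmann–Grad limit. The array may be periodic or random, and the free path at depth $y$ is of order $y^{-\lambda}$. We prove that the depth is recurrent if and only if $\lambda\ge (d-3)/2$. In particular, the Galton board is recurrent in dimension three and transient in all higher dimensions. We also find the order of the flux through a slab and, for periodic arrays, prove that the rescaled depth converges to a diffusion.

## 1. Introduction

We consider a point particle that falls under constant gravity through an infinite array of fixed convex scatterers and is reflected elastically by them. This is the Lorentz gas in a gravitational field, or Galton board; see [7] for a survey. No energy is lost, so the particle is able to climb back to the top, and the basic question is whether it does.

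Chernov and Dolgopyat [6] proved recurrence and a diffusion limit for planar periodic boards with finite horizon. Their proof rests on the mixing theory of planar dispersing billiards. For $d\ge3$, the exponential mixing theorem of Bálint and Tóth [3] assumes a bound on the complexity of singularities, and [9] reports that no example is known to satisfy it. Work on gravity in higher dimensions has dealt instead with the Markovian random flight of the Boltzmann–Grad limit. Ravishankar and Triolo [13] found its diffusion limit. Burdzy and Rizzolo [5], motivated by the three dimensional mechanical problem, let the scattering rate grow like $y^\lambda$. They showed that the random flight changes from transient to recurrent at $\lambda=(d-3)/2$, so that the physical case $d=3$, $\lambda=0$ is critical.

We prove that this threshold governs the mechanical system itself, and that all critical cases are recurrent. No complexity assumption is made.

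### 1.1. The model

Fix $d\ge2$, $g>0$ and $\lambda\ge0$. The *depth* of $q\in\mathbb R^d$ is $y=-q\cdot\mathbf e_d$. The particle has acceleration $-g\mathbf e_d$ and zero total energy, so its speed is $\sqrt{2gy}$. Put $h(y)=(1+\max(y,0))^\lambda$. Apart from depths, lengths are measured in the metric $h(y)|dq|$.

A *board* is a family of compact convex bodies $s$ with $C^\infty$ boundaries satisfying the following conditions for some $c_0>0$. Here $y_s$ is the depth of the barycenter of $s$.

* **(B1)** After dilation by $h(y_s)$, the principal curvatures of $\partial s$ lie in $[c_0,1/c_0]$, and $\partial s$ is bounded in each $C^j$, uniformly in $s$.
* **(B2)** Distinct scatterers are at distance at least $c_0$.
* **(B3)** Every segment of length $1/c_0$ contains a point lying at least $c_0$ inside a scatterer.

A *stationary board* is a random board, with nonrandom bounds, whose law is invariant under a lattice of horizontal translations. For $\lambda=0$ this includes every $\mathbb Z^d$-periodic array of disjoint balls whose interiors meet all lines (see [8, 9] for examples), and small independent perturbations of such arrays. For $\lambda>0$, take a large integer $b$ and use such an array, shrunk by $b^{-j}$, in the layer where $b^j\le h<b^{j+1}$. Let consecutive layers overlap, and discard small balls that come close to larger ones.

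A *state* on $s$ is a pair $x=(q,v)$, where $q\in\partial s$, $y>0$, and $v$ is a unit vector with $\cos\varphi:=v\cdot\mathbf n\ge0$. Here $\mathbf n$ is the outer normal. Let $\mathcal M_s$ be the set of these states. The collision map $T$ is defined almost everywhere and preserves the Liouville measure
$$d\mu=y^{(d-1)/2}\cos\varphi\,dq\,dv,$$
with $dq$ Euclidean. So does the time reversal $\iota$, and $\iota T\iota=T^{-1}$.

After a uniform random shift, a stationary board is invariant in law under all horizontal translations. For a function $\phi$ of the board and the state that is unchanged by these translations, put
$$\langle\phi\rangle=\mathbb E\sum_s\int_{\mathcal M_s}\phi\,d\mu,$$
summing over scatterers with barycenter in $[0,1)^{d-1}\times\mathbb R$. This defines a measure $\bar\mu$, finite on sets of bounded depth. By mass transport it is invariant under $T$ and $\iota$.

Our main result is the following.

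**Theorem 1.1.** *For every stationary board there is $M<\infty$ such that the following hold almost surely.*

1. *If $\lambda\ge(d-3)/2$, in particular if $d\le3$, then $\mu$-almost every trajectory returns to depth at most $M$ at arbitrarily large times.*
2. *If $\lambda<(d-3)/2$, then $y(t)\to\infty$ for a set of states of positive measure, and almost every other trajectory returns as in part 1. Among states with depth in $[L,2L]$, the $\bar\mu$-proportion with $y(t)\to\infty$ tends to $1$ as $L\to\infty$.*

We make no claim about returns to arbitrarily small depths, since the slow motion near the top can have elliptic periodic orbits [7].

The proof gives a form of Ohm's law. Let $\Phi(M,L)$ be the $\bar\mu$-measure of the states with $y_s\le M$ whose orbit reaches $\{y_s\ge L\}$ before returning to $\{y_s\le M\}$. Put
$$I(M,L)=\int_M^Ly^{\lambda-(d-1)/2}\,dy.$$

**Theorem 1.2.** *For every stationary board there are $M_1,c,C\in(0,\infty)$ such that*
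$$c\le\Phi(M,L)\,I(M,L)\le C\qquad(M\ge M_1,\ L\ge2M).$$

Thus the flux to depth $L$ in the three dimensional Galton board is of order $1/\log L$. For periodic boards we also obtain an invariance principle.

**Theorem 1.3.** *Let $\lambda=0$ and let the board be $\mathbb Z^d$-periodic. There is $\sigma>0$ with the following property. Fix $\beta\ge2\alpha>0$ and a nonzero continuous $\varrho\ge0$ with compact support in $(\alpha,\beta)$. Draw the initial state from the law proportional to $\varrho(y/L)\,d\bar\mu$, and stop at the first collision with $y_s\notin(\alpha L,\beta L)$. As $L\to\infty$, the process $L^{-1}y(L^{3/2}t)$ converges in distribution to the diffusion with generator*
$$\sigma^2\sqrt y\left(\frac{d^2}{dy^2}+\frac{d-1}{2y}\frac d{dy}\right)$$
*and initial density proportional to $\varrho(y)y^{(d-1)/2}$, stopped on leaving $(\alpha,\beta)$.*

Up to the constant, this is the limit found in [5] for the random flight. For $d\ge3$ it reaches neither $0$ nor $\infty$ in finite time, so the stopping can be omitted. Unlike the planar theorem of [6], it requires a start at macroscopic depth. Overlapping Poisson scatterers violate (B2) and (B3) and are not covered by our results.

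Several ingredients have classical sources. The description of orbits by tridiagonal matrices follows [2, 4]. Lemma 3.4 combines Hopf's argument with martingale approximation as in [10]. Proposition 2.2 plays the role of the Sinai–Chernov local ergodic theorem [14] and uses the alignment of singularities from [12]. The use of high smoothness in Lemma 3.6 is inspired by Yomdin [15].

Section 2 states the inequality on which everything depends and treats a simplified problem without gravity. Section 3 proves the inequality. Theorems 1.1 and 1.2 are proved in Section 4, and Theorem 1.3 in Section 5.

## 2. An overview of the method

For a reversible Markov chain, Theorem 1.2 would follow from Dirichlet's principle. Our substitute for a harmonic function is the conditional probability of reaching the bottom before the top, given the scatterers hit so far. Its energy is exactly twice the flux. We show that it satisfies a local Poincaré inequality, so it is close to a function of the current scatterer. For such functions, time reversal takes the place of reversibility.

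In Sections 2 and 3 the board is deterministic. Constants depend only on $d$, $\lambda$ and the bounds in (B1)–(B3), unless a subscript indicates otherwise. On $\partial s$ we use the unit of length $1/h(y_s)$. For states on the same scatterer put $|x-x'|=|q-q'|+|v-v'|$. Let $|s-s'|$ be the distance between barycenters, and let $\mu_s$ be $\mu$ normalized on $\mathcal M_s$.

Call $s$ *deep* if $y_s\ge M_0$, where $M_0$ is a large constant chosen in Section 3.1. At depths beyond $M_0/2$, flights have curvature $O(1/M_0)$ and length at least $c$, and they join scatterers with $|s-s'|\le K_0:=10/c_0$.

Write $x_k=T^kx=(q_k,v_k)\in\mathcal M_{s_k}$. For deep $s_0$, let $j^-<0<j^+$ be the nearest times, possibly infinite, at which $s_k$ is not deep. Since $(1+y)^{1+\lambda}$ is Lipschitz in our metric, a ball of radius $r$ contains at most $C(1+r)^{3d}$ scatterers. Also $\mu(\mathcal M_s)\asymp y_s^{(d-1)(1/2-\lambda)}$. Invariance of $\mu$ therefore gives, for $\phi\ge0$,
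$$\int_{\{j^-\le k\le j^+\}}\phi(x_k)\,d\mu_s\le C(1+|k|)^d\sum_{\substack{|s'-s|\le K_0|k|\\ y_{s'}\ge M_0/2}}\int\phi\,d\mu_{s'}.\tag{2.1}$$

Fix $M\ge2M_0$ and call $\{y_s\le M\}$ the *top*. Let $\mathcal B$ be a set of scatterers containing the top, and let $\tau=\inf\{k\ge0:s_k\in\mathcal B\}$. A function $u$ with values in $[0,1]$ is *admissible* if it depends only on $(s_k)_{0\le k\le\tau}$, vanishes on the top, and satisfies $u\circ T=u$ off $\mathcal B$.

For $N\ge0$, let $\mathcal F_N$ be generated by the $s_k$ with $j^-\le k\le N\wedge j^+$, by $q_{j^-}$ if $j^-$ is finite, and by $q_{j^+}$ if $j^+\le N$. Put
$$f=\mathbb E_\mu[u\mid\mathcal F_0],\qquad\nabla f=f\circ T-f,\qquad a_s=\int u\,d\mu_s,$$
with $f=a_s=0$ on scatterers that are not deep. Then $f=u$ on $\mathcal B$, and invariance of $\mu$ gives
$$\mathbb E_\mu[u\mid\mathcal F_N]=f(x_{N\wedge\tau}).\tag{2.2}$$
For deep $s$ define
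$$\mathcal E_s=\sum_{s'\text{ deep}}(1+|s-s'|)^{-5d}\|\nabla f\|_{L^2(\mu_{s'})}.$$
By the triangle inequality and (2.1),
$$\mathcal E_{s'}\le(1+|s-s'|)^{5d}\mathcal E_s,\qquad\|\mathbf 1_{k<j^+}\nabla f(x_k)\|_{L^2(\mu_s)}\le C(1+k)^C\mathcal E_s.\tag{2.3}$$

**Theorem 2.1.** *There is $M_1$ such that, if $M\ge M_1$ and $u$ is admissible, then for all deep $s,s'$ with $|s-s'|\le K_0$,*
$$\|f-a_s\|_{L^{4/3}(\mu_s)}+|a_s-a_{s'}|\le C\mathcal E_s.$$

### 2.1. Motion without gravity

We begin with the system seen at infinite depth. Here $\lambda=0$, flights are straight, all of $\mathbb R^d$ is accessible, and $d\mu=\cos\varphi\,dq\,dv$.

**Proposition 2.2.** *Let $\chi$ be bounded with $\chi\circ T=\chi$ almost everywhere. Suppose that on $\{\cos\varphi>0\}$ its distributional differential $D\chi$ is a measure, and that $V=\cos\varphi\,|D\chi|$ satisfies $\sup_sV(\mathcal M_s)<\infty$. Then $\chi$ is constant almost everywhere.*

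*Proof.* Write $D\chi=\xi|D\chi|$. The symplectic form identifies the covector $\xi$ with a variation $(\delta q,\delta v)$ of the outgoing line, with both components orthogonal to $v$:
$$\xi(\dot q,\dot v)=\delta v\cdot\dot q-\delta q\cdot\dot v.$$
This identification commutes with the dynamics, and $|\xi|\ge c|\delta q|$.

Let $Q=\delta q\cdot\delta v$. During a flight, $Q'=|\delta v|^2$ and $(|\delta q|^2)'=2Q$. At a collision, $|\delta q|$ is unchanged and $Q$ increases by at least $c\cos\varphi\,|\delta q|^2$. By (B3), collisions with $\cos\varphi\ge c$ occur with bounded gaps. So if $Q\ge0$ initially, then $|\delta q|$ grows exponentially.

Let $O_n$ be the open set of states whose first $n$ flights involve no tangency. The complement of $\bigcap_nO_n$ lies in countably many smooth hypersurfaces, each defined by the tangency of a future flight. At the point of tangency the conormal corresponds to $\delta q=0$, $\delta v=\mathbf n$. Hence it has $Q<0$ at time zero. On a smooth hypersurface, $\xi$ is conormal $|D\chi|$-almost everywhere [1, Theorem 3.77]. Thus $V$-almost every state with $Q(\xi)\ge0$ lies in every $O_n$.

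On $O_n$, the map $T^n$ is a diffeomorphism onto its image, preserving $\mu$ and $\chi$. Therefore
$$\int_{O_n\cap\mathcal M_s}|\xi\circ(DT^n)^{-1}|\,dV=V\big(T^n(O_n\cap\mathcal M_s)\big)\le Cn^d.$$
Fatou's lemma gives $V(Q\ge0)=0$. If $Q<0$ just after a collision, then $Q<0$ just before it, so time reversal gives $V(Q<0)=0$.

Hence $\chi$ is constant on each $\mathcal M_s$. A generic line through two given scatterers meets a finite sequence of scatterers between them. Consecutive ones are joined by an open set of flights, so the constants agree. ∎

## 3. The general model

### 3.1. Basic estimates

We describe orbits by their endpoints, in a way that stays smooth at tangential collisions.

A *word* is a sequence $s_0,\dots,s_n$ with $y_{s_k}\ge M_0/2$ and $0<|s_k-s_{k+1}|\le K_0$. A *chain* with this word is a sequence $q_k\in\partial s_k$. Join consecutive points by the short parabolic arc of zero energy, ignoring obstacles. Let $v_k^-$ and $v_k^+$ be the directions of arrival and departure at $q_k$, and let $\omega_k$ be the direction of $q_{k+1}-q_k$. As functions of $(q_k,q_{k+1})$, the differences $v_k^+-\omega_k$ and $v_{k+1}^--\omega_k$ are $O(1/M_0)$ in each $C^j$. Consecutive units of length have ratio $1+O(1/M_0)$.

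Let $P_k$ be the projection on the tangent plane at $q_k$. For $0<k<n$ put
$$\mathbf z_k=v_k^+-v_k^-,\qquad\mathbf m_k=v_k^++v_k^-,\qquad F_k=P_k\big(\mathbf z_k-(\mathbf n_k\cdot\mathbf m_k)\mathbf m_k\big).$$
The reflection law reads $P_k\mathbf z_k=0$, $\mathbf n_k\cdot\mathbf m_k=0$. Since $\mathbf z_k\perp\mathbf m_k$,
$$F_k\cdot\mathbf m_k=-(\mathbf n_k\cdot\mathbf m_k)\big(\mathbf n_k\cdot\mathbf z_k+|P_k\mathbf m_k|^2\big).\tag{3.1}$$

A *$\rho$-chain* is a chain whose arcs enter no scatterer by more than $\rho$ and which satisfies
$$|P_k\mathbf z_k|+|\mathbf n_k\cdot\mathbf m_k|\le\rho,\qquad \mathbf n_k\cdot\mathbf z_k\ge-\rho.$$
On an orbit, the last factor in (3.1) is $2\cos\varphi_k+4\sin^2\varphi_k\ge2$. So for a small constant $\rho_0$ it is at least $1$ on $\rho_0$-chains, and there $F_k=0$ is equivalent to the reflection law. A $\rho_0$-chain with $F=0$ is a *virtual orbit*. It may cut slightly through scatterers or have slightly negative $\cos\varphi_k$.

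By (B3) there is $K$ such that any $K$ consecutive interior collisions of a $\rho_0$-chain include one with $|\mathbf z_k|\ge c$. Call such a collision *steep*. Let $A=(P_k\,\partial F_k/\partial q_l)_{0<k,l<n}$, a block tridiagonal matrix.

**Lemma 3.1.** *If $\rho_0$ and $1/M_0$ are small, there is $\theta<1$ such that:*

*(a) two orbits with the same word satisfy $|q_k-q_k'|\le C(\theta^k|q_0-q_0'|+\theta^{n-k}|q_n-q_n'|)$;*

*(b) for every $\rho_0$-chain, $A$ is invertible and $\|(A^{-1})_{kl}\|\le C\theta^{|k-l|}$.*

*Proof.* In (a), let $e=q-q'$ and $b=0$, and let $\Delta$ denote differences. In (b), let $e$ be a tangent vector with $e_0=e_n=0$, let $b=Ae$, and let $\Delta$ be the derivative along $e$. Put
$$\alpha_k=|\Delta\omega_k|,\qquad r_k=|b_k|+(\rho_0+1/M_0)(|e_{k-1}|+|e_k|+|e_{k+1}|).$$
In both cases,
$$e_k\cdot\Delta\mathbf n_k\ge c|e_k|^2,\qquad e_k\cdot\Delta\mathbf z_k\ge c|\mathbf z_k||e_k|^2-C|e_k|r_k,\qquad|\mathbf m_k\cdot\Delta\mathbf n_k|\le|\Delta\mathbf m_k|+Cr_k.\tag{3.2}$$
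In (a) this follows from convexity, $\mathbf z=|\mathbf z|\mathbf n$ and $\mathbf n\cdot\mathbf m=0$. In (b), differentiating (3.1) and the definition of $F_k$ shows that $\Delta(\mathbf n_k\cdot\mathbf m_k)$ and $\Delta(P_k\mathbf z_k)$ are $O(r_k)$. The tangential part of the latter is $P_k\Delta\mathbf z_k-(\mathbf n_k\cdot\mathbf z_k)\Delta\mathbf n_k$, and (3.2) follows.

We also have $(e_{k+1}-e_k)\cdot\Delta\omega_k\ge c\alpha_k^2$ and $\Delta\mathbf z_k=\Delta\omega_k-\Delta\omega_{k-1}+O(r_k)$. Summation by parts over an interval $[i,j]$ gives
$$\sum_{i\le k<j}\alpha_k^2+\sum_{i<k<j}|\mathbf z_k||e_k|^2\le C\Big(|e_i|^2+|e_j|^2+\sum_{i<k<j}|e_k|r_k\Big).\tag{3.3}$$
The last sum also absorbs the changes of unit.

Next, $e_k=t\,v_k^-+O(|e_{k-1}|+\alpha_{k-1}+r_k)$, where $t=O(|e_{k-1}|+|e_k|)$ is the change in the length of the chord. Take the scalar product with $\Delta\mathbf n_k$, and use $2v_k^-=\mathbf m_k-\mathbf z_k$ and (3.2). This yields
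$$|e_k|^2\le C\big(|e_{k-1}|^2+\alpha_{k-1}^2+\alpha_k^2+|\mathbf z_k||e_k|^2+r_k^2\big).$$
Iterate at most $K$ times, back to a steep collision or to $i$. Then apply (3.3) and absorb the small terms:
$$\sum_{i\le k\le j}|e_k|^2\le C\Big(|e_i|^2+|e_j|^2+\sum_{i<k<j}|b_k|^2\Big).$$

For (a), let $l$ minimize $|e_l|$. Then $\sum_{k=i}^l|e_k|^2\le2C|e_i|^2$, so these sums decrease geometrically in $i$. The same holds on the other side of $l$.

For (b), we have shown $\|A^{-1}\|\le C$ in $\ell^2$. Conjugating $A$ by the weights $\theta^{-|k-l|}$, with $l$ fixed, changes it by $O(1-\theta)$. For $\theta$ near $1$ the inverse stays bounded, which is the claim. ∎

**Lemma 3.2.** *After decreasing $\rho_0$ and increasing $\theta<1$, the following hold.*

*(a) If $q$ is a $\rho_0$-chain and $q'$ has the same word, with $\max_k|q_k-q_k'|\le\rho_0$, then*
$$|q_k-q_k'|\le C\Big(\theta^k|q_0-q_0'|+\theta^{n-k}|q_n-q_n'|+\sum_l\theta^{|k-l|}|F_l(q)-F_l(q')|\Big).$$

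*(b) For $\rho\le c$, every $\rho$-chain is within $C\rho$ of a virtual orbit with the same word and endpoints. Its points are smooth functions of the endpoints, with derivatives of each order bounded uniformly in $n$.*

*Proof.* Use charts centered at the $q_k$. The mean value theorem expresses $F(q)-F(q')$ through endpoint terms and a tridiagonal matrix within $C\rho_0$ of $A$. The inverse of that matrix decays as in Lemma 3.1(b), which gives (a). In the supremum norm, $A^{-1}$ and the derivatives of $F$ are bounded independently of $n$. The implicit function theorem gives (b). ∎

For a virtual orbit define, in orthonormal frames,
$$\gamma_0=\det\frac{\partial(P_0v_0^+)}{\partial q_1},\qquad\gamma_k=\det\frac{\partial F_k}{\partial q_{k+1}}\quad(0<k<n),\qquad p(q)=\frac{\prod_{k<n}|\gamma_k|}{|\det A|}.$$
In local units $d\mu=W(q)\,dq\,d(Pv)$, where $W\asymp\mu(\mathcal M_s)$ on $\partial s$.

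**Lemma 3.3.** *(a) On virtual orbits, the Jacobian of $(q_0,q_n)\mapsto(q_k,P_kv_k^+)$ is $p\,W(q_0)/W(q_k)$. On orbits with a given word, $(q_0,q_n)$ are injective coordinates and $d\mu=W(q_0)\,p\,dq_0\,dq_n$.*

*(b) On orbits, $|\gamma_0|\asymp\cos\varphi_0\cos\varphi_1$ and $|\gamma_k|\asymp\cos\varphi_{k+1}$ for $k>0$.*

*(c) We have $\log|\det A|=\sum_k\ell_k$ with $|\ell_k|\le C$. For two orbits indexed by arbitrary finite intervals,*
$$|\ell_k(q)-\ell_k(q')|\le C\sum_l\theta^{|k-l|}\min(1,|q_l-q_l'|),$$
*where the minimum is read as $1$ if only one of the two points is defined.*

*(d) If an orbit $q$ is cut at a steep collision into $q^1$ and $q^2$, then $p(q)\le Cp(q^1)p(q^2)$.*

*Proof.* (a) We have $\partial q_1/\partial q_n=-(A^{-1})_{1,n-1}\,\partial F_{n-1}/\partial q_n$. The complementary minor is block triangular, so Jacobi's identity gives the case $k=0$. The forms $\sqrt y\,v\cdot dq$ at the two ends of an arc differ by the differential of its action, and $Pv$ is unchanged at a collision. Hence the symplectic volumes at all indices agree. Injectivity is Lemma 3.1(a).

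(b) As a function of $q_{k+1}\in\mathbb R^d$, the direction $v_k^+$ has a differential with kernel $\mathbb Rv_{k+1}^-$, uniformly nondegenerate on the orthogonal complement. Its determinant on the tangent plane is thus of order $\cos\varphi_{k+1}$. For $k=0$, the projection $P_0$ contributes $\cos\varphi_0$.

For $k>0$, the derivative of $F_k$ in $v_k^+$ is $e\mapsto Pe-(\mathbf n\cdot e)\mathbf m$ on $(v^+)^\perp$. A vector in its kernel equals $(\mathbf n\cdot e)(\mathbf n+\mathbf m)$. Since $(\mathbf n+\mathbf m)\cdot v^+=\cos\varphi+2\sin^2\varphi>0$, the kernel is trivial. By compactness the determinant is of order one.

(c) Let $A_k$ be the restriction of $A$ to indices at most $k$, and put $\ell_k=-\log|\det(A_k^{-1})_{kk}|$. The block $(A_k^{-1})_{kk}$ and its inverse, a Schur complement, are bounded by Lemma 3.1(b). Extend both matrices by the identity outside their index sets and apply $A_k^{-1}-A_k'^{-1}=A_k^{-1}(A_k'-A_k)A_k'^{-1}$.

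(d) This follows from (b) and (c). ∎

### 3.2. Exchanging futures

The *margin* $R$ of an arc is the least of three numbers: the values of $\cos\varphi\,|\cos\varphi|$ at its two ends, and its distance from all other scatterers. It is a Lipschitz function of the endpoints. A virtual orbit with positive margins is an orbit. We write $R(x)$ for the margin of the flight leaving $x$. Then
$$\mu_s\big(\text{states within }\varepsilon\text{ of }\{R\le\varepsilon\}\big)\le C\varepsilon.\tag{3.4}$$
Indeed, for such a state either $\cos^2\varphi\le C\varepsilon$, or the minimal signed distance from its continued parabola to one of boundedly many other scatterers is $O(\varepsilon)$. Near its zero set, this distance is a smooth function of $v$ whose gradient is bounded below, by (B2).

Let
$$G_\delta=\{x:R(x_k)\ge\delta\theta^{|k|/2}\text{ for }j^-\le k<j^+\}.$$
By (2.1) and (3.4), $\mu_s(G_\delta^c)\le C\delta$.

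**Lemma 3.4.** *There is $c_1>0$ such that for all $\delta\in(0,1)$, deep $s$ and admissible $u$,*
$$\iint_{x,x'\in G_\delta,\ |x-x'|\le c_1\delta}|f(x)-f(x')|^{3/2}\,d\mu_s\,d\mu_s\le C_\delta\,\mathcal E_s^{3/2}.$$

*Proof.* Fix a large $n$ and represent each state by its orbit on $[j^-\vee(-n),\,j^+\wedge n]$. No constant below depends on $n$.

*Step 1: the exchange.* Let $\rho_1$ be a small constant and suppose $|x-x'|\le\rho_1$. The chain equal to $q_k$ for $k<0$ and to $q_k'$ for $k\ge0$ is a $C|x-x'|$-chain, and $F_k=0$ unless $k\in\{-1,0\}$. Lemma 3.2 gives a virtual orbit $w$ with the same word and endpoints, within $C|x-x'|\theta^{|k|}$ of this chain at index $k$. Define $w'$ by interchanging $x$ and $x'$. The distance $|w-w'|$ refers to the states at time zero.

Let $\zeta:\mathbb R\to[0,1]$ be Lipschitz, equal to $0$ below $1/4$ and to $1$ above $1/2$. Let $\Gamma(x,x')$ be the minimum of
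$$1-\zeta(|x-x'|/\rho_1),\qquad 1-\zeta(|w-w'|/\rho_1),\qquad\zeta\big(R_k/(\delta\theta^{|k|/2})\big),$$
where $R_k$ runs over the margins of all flights of $x,x',w,w'$. Put $\Gamma=0$ when $|x-x'|>\rho_1$.

On $\{\Gamma>0\}$, both $w$ and $w'$ are orbits. By the local uniqueness in Lemma 3.2(a), the map $S(x,x')=(w,w')$ is an involution of this set preserving $\Gamma$. In endpoint coordinates it just exchanges the two final points. Put
$$J=\frac{p(w)p(w')}{p(x)p(x')},\qquad\Theta=\Gamma\min(1,J).$$
By Lemma 3.3(a), the measure $\Theta\,d\mu_s\,d\mu_s$ is invariant under $S$.

Write $\log J=\sum_kt_k$, where $t_k$ collects the four terms $\pm(\log|\gamma_k|-\ell_k)$. On $\{\Gamma>0\}$ we have $|\gamma_k|\ge c\delta\theta^{|k|/2}$. For $k<0$, compare $w$ with $x$ and $w'$ with $x'$. For $k\ge0$, use the opposite pairing. Lemma 3.3(c) gives
$$|t_k|\le C_\delta\theta^{|k|/3}.\tag{3.5}$$
If $x,x'\in G_\delta$ and $|x-x'|\le c_1\delta$ with $c_1$ small, then $\Gamma=1$, and hence $\Theta\ge c_\delta$.

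*Step 2: regularity of $\Theta$.* Let $\Theta_N$ be the conditional expectation of $\Theta(\cdot,x')$ given $\mathcal F_N$. We claim that
$$\iint|\Theta-\Theta_N|\,d\mu_s\,d\mu_s\le C_\delta e^{-cN}\qquad(N\le n).\tag{3.6}$$
We may assume $N$ is large. Discard the states with $R(x_k)<\theta^{|k|/2}$ for some $k\in[j^-,j^+)$ with $|k|>N/4$. They have measure at most $Ce^{-cN}$.

Let $x,\tilde x,x'$ be remaining states, with $x$ and $\tilde x$ in the same atom of $\mathcal F_N$. If $j^+\le N$, then $x=\tilde x$ by Lemma 3.1(a). Otherwise that lemma gives $|q_l-\tilde q_l|\le C\theta^{N-l}$ for $l\le N$. Suppose one of $\Gamma(x,x')$, $\Gamma(\tilde x,x')$ is positive, so that both exchanges are defined. By Lemma 3.2(a), replacing $x$ with $\tilde x$ moves $w$ and $w'$ by at most $C\theta^{N/2}$ at indices $l\le N/2$.

The entries of $\Gamma$ with $|k|>N/4$ equal $1$ in both cases, and the others change by at most $C_\delta e^{-cN}$. If both values of $\Gamma$ are positive, the sum of the $t_k$ with $|k|\le N/4$ changes by at most $C_\delta e^{-cN}$, by Lemma 3.3(c). The remaining $t_k$ are controlled by (3.5). Thus $|\Theta(x,x')-\Theta(\tilde x,x')|\le C_\delta e^{-cN}$, which proves (3.6).

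*Step 3.* Put
$$\psi=|f(x)-f(x')|^{1/2}\operatorname{sgn}(f(x)-f(x')),\qquad\Lambda=\iint\Theta|\psi|^3.$$
The map $S$ keeps the two truncated pasts and exchanges the two truncated future words. Approximating $\psi$ and $u$ in $L^1$ by functions of these data, we obtain
$$\iint\Theta\psi\,(u(x)-u(x'))=o(1)\qquad(n\to\infty).$$
By symmetry in $x,x'$ and by (2.2),
$$\Lambda=-2\iint\Theta\psi\,(u-f)(x)+o(1)=-2\sum_{N<n}\iint(\Theta-\Theta_N)\,\psi\,\mathbf 1_{N<\tau}\nabla f(x_N)+o(1).$$
Since $\psi(\cdot,x')$ is $\mathcal F_0$-measurable, $\iint|\Theta-\Theta_N||\psi|^3\le2\Lambda$. Hölder's inequality with exponents $3,6,2$, together with (3.6) and (2.3), bounds the $N$th term by $C_\delta\Lambda^{1/3}e^{-cN}\mathcal E_s$. Thus $\limsup_n\Lambda\le C_\delta\mathcal E_s^{3/2}$. The lower bound on $\Theta$ from Step 1 finishes the proof. ∎

We next obtain a Poincaré inequality in measure. Let $b_s$ be a median of $f$ under $\mu_s$.

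**Lemma 3.5.** *For every $\kappa>0$ there are $M_\kappa$ and $C_\kappa$ such that, for admissible $u$, $y_s\ge M_\kappa$ and $|s-s'|\le K_0$,*
$$\mu_{s'}(|f-b_s|>C_\kappa\mathcal E_s)\le\kappa.$$

*Proof.* Otherwise there is a sequence of boards, admissible functions, scatterers and numbers $t>0$ with
$$y_s\to\infty,\qquad \mathcal E_s/t\to0,\qquad \mu_{s'}(|f-b_s|>t)>\kappa.$$
With a suitable sign, the functions $\chi_i=\min(1,(f-b_s)_\pm/t)$ vanish on at least half of $\mathcal M_s$ and equal $1$ on a proportion at least $\kappa/2$ of $\mathcal M_{s'}$.

Center the boards at $s$ and dilate by $h(y_s)$. Along a subsequence they converge locally smoothly to a board as in Section 2.1. Identify the state spaces through $(\mathbf n,v)$. The collision maps then converge almost everywhere, and the densities of the normalized invariant measures converge.

Fix any scatterer $s''$ of the limit and a small $r>0$. Apply Lemma 3.4 with $\delta=r/c_1$, and use (2.3) and $\mu_{s''}(G_\delta^c)\le Cr$. With $dx'$ denoting Riemannian volume, we get
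$$\limsup_i\iint_{|x-x'|\le r,\ \cos\varphi(x)\ge\sqrt r}|\chi_i(x)-\chi_i(x')|\,d\mu_{s''}(x)\,dx'\le Cr\cdot r^{2d-2}.$$
Here we used that the two cosines are comparable. The constant does not depend on $s''$ or $r$.

Mollify at scale $r$ in a finite atlas. On $\{\cos\varphi\ge\sqrt r\}$, and for large $i$, the mollification is within $Cr$ of $\chi_i$ in $L^1(\mu_{s''})$, and its gradient has norm at most $C$ in that space. Hence a subsequence of $\chi_i$ converges in $L^1$ on every scatterer, and the limit $\chi$ satisfies the variation bound in Proposition 2.2.

By (2.3), $\chi_i\circ T-\chi_i\to0$ locally in $L^2$, so $\chi$ is invariant. It is not constant, which contradicts Proposition 2.2. ∎

### 3.3. Nearly tangential flights

It remains to show that orbits soon leave the exceptional sets in the last two lemmas. The next estimate replaces a complexity assumption. We write $|E|$ for measure with respect to $dq\,d(Pv)$.

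**Lemma 3.6.** *Let $\mathcal W$ be a set of orbits $(q_0,\dots,q_n)$ with distinct words and a common $s_0$, and fix $0\le k<n$. Let $E$ be the set of values $(q_k',P_kv_k'^+)$ taken by virtual orbits $q'$ that have the word of some $q\in\mathcal W$ and satisfy $|q_l'-q_l|\le\theta^{\min(l,n-l)}$ for all $l$. For every $\varepsilon>0$,*
$$\sum_{q\in\mathcal W}p(q)\le C_\varepsilon e^{\varepsilon n}|E|^{1/2}+e^{-n}.$$
*In particular, the sum is always at most $C_\varepsilon e^{\varepsilon n}$.*

*Proof.* Fix a small $\alpha>0$. There are at most $C^n$ words, and $p\le C^n\prod_l\cos\varphi_l$ by Lemma 3.3. We can therefore choose $\eta>0$ so that orbits having more than $\alpha n$ collisions with $\cos\varphi<\eta$ contribute at most $e^{-n}$. Remove them from $\mathcal W$.

Let $\rho$ be a sufficiently small multiple of $\eta^2$, and let $B_q$ be the ball of radius $\rho$ about $(q_0,q_n)$. By Lemma 3.2, each pair of endpoints in $B_q$ gives a virtual orbit $q'$ with $|q_l'-q_l|\le C\rho\,\theta^{\min(l,n-l)}$.

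We count how many of these virtual orbits can give the same point of $E$. That point determines $v_k'^\pm$ up to two choices. Given $(q_l',v_l'^+)$, there are boundedly many possibilities for $q_{l+1}'$. If $\cos\varphi_{l+1}\ge\eta$ on $q$, there is only one: the first point where the parabola enters a scatterer other than $s_l$ with $\cos\varphi\ge\eta/2$. An earlier such entry would penetrate by $c\eta^2>C\rho$, which is impossible. The same reasoning applies backwards. The multiplicity is therefore at most
$$N=2\sum_{i\le\alpha n}\binom ni C^i.$$
Lemma 3.3(a) and the area formula give
$$\sum_{q\in\mathcal W}\int_{B_q}p\le Cn^dN|E|.$$

On $B_q$, the function $p$ is the absolute value of the smooth function $\prod\gamma_l/\det A$. By Lemmas 3.1(b) and 3.2(b), its $C^j$ norm is at most $C_jn^jC^n$, where $C$ does not depend on $j$. For $j$ large in terms of $\alpha$, interpolation between $L^1$ and $C^j$ in dimension $2d-2$ yields
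$$p(q)\le C_\alpha\Big(\int_{B_q}p\Big)^{1-\alpha}(n^jC^n)^\alpha.$$
Summing over at most $C^n$ words with Hölder's inequality gives
$$\sum_{q\in\mathcal W}p(q)\le C_\alpha(n^dN|E|)^{1-\alpha}(n^jC^{2n})^\alpha.$$
Since $|E|\le Cn^{3d}$, the claim follows by taking $\alpha$ small. ∎

Given $\delta$ and $\kappa$, let $G^*$ consist of the states $x\in G_\delta\cap\mathcal M_s$, with $s$ deep, such that
$$\mu_s\{x'\in G_{\delta/2}:|x-x'|\le c_1\delta/2\}\ge2\kappa.$$

**Proposition 3.7.** *There are $\delta,\kappa\in(0,1/2)$ such that for every deep $s$ and every $n$,*
$$\mu_s\big(j^+>3n,\ x_j\notin G^*\text{ for all }n\le j\le2n\big)\le Ce^{-cn}.$$

*Proof.* We choose, in this order, a large integer $m_0$, then $\delta=\theta^{m_0/2}$, then $m_1\ge m_0$, and finally $\kappa$. Call $[k-m,k+m]$ *marked* if one of the following holds:

1. $m\ge m_0$ and $R(x_k)\le\theta^{m/2}$;
2. $m=m_1$ and $x_k\in G_\delta\setminus G^*$.

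Every $j$ with $x_j\notin G^*$ lies in a marked interval. By (2.1) and (3.4), outside a set of measure $Ce^{-cn}$ all marked intervals meeting $[n,2n]$ have $m\le n/2$. Vitali's lemma then gives disjoint marked intervals in $[0,3n]$ whose radii sum to at least $n/9$. Shorten each by at most $K$ at either end, so that its endpoints are steep.

Apply Lemma 3.6 to orbit segments on one such interval, with a given initial scatterer and the index $k$. In case 1, (3.4) gives $|E|\le Cm^C\theta^{m/2}$.

In case 2, choose $m_1$ so large that each virtual orbit in the lemma has margins at least $\frac\delta2\theta^{|l-k|/2}$ for $|l-k|\le m/2$, and has its state at time $k$ within $c_1\delta/4$ of $G_\delta\setminus G^*$. Those of these states that are not in $G_{\delta/2}$ violate a margin condition more than $m/2$ steps away, so they have measure at most $Cm^C\theta^{m/4}$. The others are covered by $C_\delta m^C$ balls of radius $c_1\delta/2$ centered in $G_\delta\setminus G^*$, so they have measure at most $C_\delta m^C\kappa$. Choose $\kappa$ to make this less than $\theta^{m_1}$.

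In both cases the sum of $p$ over distinct words is at most $C_*e^{-c_*m}$, where $C_*$ and $c_*$ do not depend on $m_0$ or $m_1$. For a gap of length $l$ between the intervals, the sum is at most $C_\varepsilon e^{\varepsilon l}$.

By Lemma 3.3(a), the $\mu_s$-measure of a set of orbits is at most $C\sum_{\text{words}}\sup p$. Factor $p$ using Lemma 3.3(d), and sum over all placements of the intervals. The result is at most
$$C_\varepsilon e^{3\varepsilon n-c_*n/18}\Big(1+C_\varepsilon\sum_{m\ge m_0}e^{-c_*m/2}\Big)^{3n}.$$
This is exponentially small if $\varepsilon$ is small and $m_0$ is then taken large. ∎

*Proof of Theorem 2.1.* Take $\delta,\kappa$ from Proposition 3.7 and $M_1=\max(M_\kappa,2M_0)$. On the top, $f=b_s=0$. Since $\kappa<1/2$, Lemma 3.5 gives $|b_s-b_{s'}|\le C\mathcal E_s$ for deep $s,s'$ with $|s-s'|\le K_0$.

If $x\in G^*\cap\mathcal M_s$, then among the states $x'$ in the definition of $G^*$, a set of measure at least $\kappa$ satisfies $|f(x')-b_s|\le C\mathcal E_s$. Lemma 3.4, applied with $\delta/2$, therefore gives
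$$\|\mathbf 1_{G^*}(f-b_s)\|_{L^{3/2}(\mu_s)}\le C\mathcal E_s.$$

Let $N$ be the first $k\ge0$ for which $x_k$ is in $G^*$ or on the top. Proposition 3.7 gives $\mu_s(N\ge k)\le Ce^{-ck}$. We have
$$|f(x)-b_s|\le\sum_{k\ge0}\mathbf 1_{N>k}\big(|\nabla f(x_k)|+|b_{s_{k+1}}-b_{s_k}|\big)+\sum_{k\ge0}\mathbf 1_{N=k}|f(x_k)-b_{s_k}|.$$
By (2.1) and (2.3), the terms with index $k$ have $L^{3/2}$ norm at most $C(1+k)^C\mathcal E_s$. They vanish off $\{N\ge k\}$, so their $L^{4/3}$ norm is at most $Ce^{-ck}\mathcal E_s$. Hence $\|f-b_s\|_{4/3}\le C\mathcal E_s$. Since $a_s$ is the mean of $f$, the theorem follows. ∎

## 4. Power function density: proofs of Theorems 1.1 and 1.2

Now let the board be stationary, with $M\ge M_1$ and $L\ge2M$. Call $\{y_s\ge L\}$ the *bottom*. Let $u=u_L$ be the indicator of reaching the bottom before the top. It is admissible with $\mathcal B$ the union of the two. Write $\Phi=\Phi(M,L)$, regard $a$ and $\mathcal E$ as functions of the state, and put $\mathcal E=0$ off the deep scatterers.

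**Lemma 4.1.** *We have $\langle(\nabla f)^2\rangle=2\Phi$ and $\langle\mathcal E^2\rangle\le C\Phi$. If $\phi$ and $b$ are bounded and constant on each $\mathcal M_s$, with $\phi=0$ on the top and $\phi=1$ on the bottom, then*
$$\Phi=\Big\langle\big((f-b)\circ T+\tfrac12\nabla b\big)\,\nabla\phi\Big\rangle.\tag{4.1}$$

*Proof.* By invariance, $\langle\nabla\psi\rangle=0$ for every bounded $\psi$ that is constant on the bottom. Off $\mathcal B$, we have $\mathbb E_\mu[\nabla f\mid\mathcal F_0]=0$ by (2.2). Hence
$$\langle f\nabla f\rangle=\langle\phi\nabla f\rangle=\langle\mathbf 1_{\rm bottom}\nabla f\rangle=-\langle\mathbf 1_{\rm top}\,f\circ T\rangle=-\langle\mathbf 1_{\rm top}\,u\circ T\rangle=-\Phi.$$
The fourth equality holds because $s_{-1}$ is $\mathcal F_0$-measurable.

Expanding $\langle\nabla(f^2)\rangle=0$ gives $\langle(\nabla f)^2\rangle=2\Phi$. The bound on $\langle\mathcal E^2\rangle$ follows by Cauchy–Schwarz and mass transport, using the growth bounds preceding (2.1).

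Expanding $\langle\nabla(\phi f)\rangle=0$ gives $\Phi=\langle(f\circ T)\nabla\phi\rangle$. The measure preserving map $\iota T$ interchanges $s_0$ and $s_1$, so $\langle(b+b\circ T)\nabla\phi\rangle=0$. This proves (4.1). ∎

Let $\sum^*$ denote summation over the deep scatterers meeting the vertical axis. By (B3), consecutive ones satisfy $|s-s'|\le K_0$. The horizontal projection of $s$ has Euclidean area of order $h(y_s)^{1-d}$. Stationarity therefore gives, for nonnegative functions $\phi$ of a deep scatterer,
$$\langle\phi\rangle\asymp\mathbb E\sum\nolimits^*y_s^{(d-1)/2}\phi_s.\tag{4.2}$$
Thus the variable $\Xi_L=(\sum^*y_s^{(d-1)/2}\mathcal E_s^2)^{1/2}$ satisfies $\mathbb E\,\Xi_L^2\le C\Phi$.

The axis meets $O(y^\lambda)$ scatterers per unit of depth. For deep $s,s'$ on the axis with $y_s\le y_{s'}$, Theorem 2.1 and Cauchy–Schwarz yield
$$|a_s-a_{s'}|\le C\,\Xi_L\,I(y_s-C,\,y_{s'}+C)^{1/2}.\tag{4.3}$$

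*Proof of Theorem 1.2.* Apply (4.3) to the last top scatterer and the first bottom scatterer on the axis. Squaring and taking expectations gives $1\le C\Phi I(M,L)$.

For the upper bound, use (4.1) with $b=a$ and with $\phi=I(M,y_s)/I(M,L)$ between the top and the bottom. Then $\nabla\phi$ is supported at depths in $[M-C,L+C]$, and $|\nabla\phi|\le Cy^{-(d-1)/2}/I(M,L)$. A layer of unit thickness at depth $y$ has $\bar\mu$-measure $O(y^{\lambda+(d-1)/2})$. Theorem 2.1 and Cauchy–Schwarz give
$$\Phi\le C\langle\mathcal E^2\rangle^{1/2}I(M,L)^{-1/2}\le C\,\Phi^{1/2}I(M,L)^{-1/2}.\qquad∎$$

*Proof of Theorem 1.1.* Take $M=M_1$. Let $Z$ be the set of states whose forward orbit avoids the top and has $\liminf_ky_{s_k}<\infty$. We first show that $Z$ is null.

An orbit in $Z$ visits a set of finite $\bar\mu$-measure infinitely often. So, up to a null set, $Z$ lies in the conservative part of the Hopf decomposition of $T$. In that part, almost every orbit visits a given set either never or infinitely often in both directions of time. Therefore $\mathbf 1_Z=\mathbf 1_Z\circ\iota=\mathbf 1_Z\circ T$ almost everywhere.

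The function $\mathbf 1_Z$ is admissible with $\mathcal B$ equal to the top. By the last identities it is $\mathcal F_0$-measurable and has $\mathcal E=0$. Theorem 2.1 shows that its means $a_s$ are all equal, hence zero. Consequently, almost every orbit either visits the top infinitely often or has $y_{s_k}\to\infty$.

In both cases the collision times tend to infinity almost everywhere. In the first case this follows from conservativity, and in the second from the formula $\sqrt{2gy}$ for the speed. Moreover, $u_L$ decreases almost everywhere to the indicator $u_\infty$ of the event that the orbit avoids the top and $y(t)\to\infty$.

If $\lambda\ge(d-3)/2$, then $I(M,L)\to\infty$, so $\Xi_L\to0$ in $L^2$ by Theorem 1.2. Applying (4.3) with $s$ on the top, and then (4.2), we get $u_\infty=0$ almost everywhere. This proves part 1, after increasing $M$ by the diameter of a scatterer.

If $\lambda<(d-3)/2$, then $\mathbb E\,\Xi_L^2$ is bounded, so $\Xi=\liminf_L\Xi_L$ is in $L^2$. Apply (4.3) with $s'$ on the bottom and let $L\to\infty$. For $s$ on the axis,
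$$\int(1-u_\infty)\,d\mu_s\le C\,\Xi\,I(y_s-C,\infty)^{1/2}.$$
The right side tends to zero as $y_s\to\infty$. Together with (4.2), this proves part 2. ∎

## 5. Periodic boards: Theorem 1.3

Let $\nu$ be the law of the two-sided word, modulo $\mathbb Z^d$, for the billiard without gravity on the torus. This law is ergodic. Indeed, a bounded invariant function agrees almost everywhere with a function of the future and with a function of the past. The proof of Lemma 3.4 applies without gravity, with $f=u$ and $\mathcal E=0$. The mollification in Lemma 3.5 then verifies the hypothesis of Proposition 2.2.

Let $\eta=\lfloor y_{s_0}\rfloor$ and $\Delta=\nabla\eta$. A *test function* is a function of $r=\eta/L$ and of finitely many letters of the word modulo $\mathbb Z^d$, continuous in $r$. Let $\nu_L$ be $\bar\mu$ restricted to $\alpha/2\le r\le2\beta$ and divided by a suitable constant times $L^{(d+1)/2}$. On test functions it converges to $\bar\nu=r^{(d-1)/2}dr\otimes\nu$, because finite pieces of orbits converge almost everywhere. Weak limits below are taken against test functions.

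**Lemma 5.1.** *If $\chi_L$ is $\mathcal F_0$-measurable and bounded in $L^{4/3}(\nu_L)$, then every weak limit depends only on $r$ and the past word.*

*Proof.* It suffices to show that, for a function $G$ of finitely many future letters,
$$\lim_{k\to\infty}\limsup_{L\to\infty}\big\|\mathbb E_\mu[G\mid\mathcal F_0]-\mathbb E_\mu[G\mid s_{-2k},\dots,s_0]\big\|_{L^1(\nu_L)}=0.\tag{5.1}$$
Choose $x,x'$ independently given a common word $s_{-2k},\dots,s_0$, and perform the exchange of Lemma 3.4 at time $-k$. It preserves the common word, and hence the law of the pair weighted by $\Theta$.

At time $-k$, both states lie in $G_\delta$ with probability at least $1-C\delta$. By Lemma 3.1(a), the four orbits involved are within $C\theta^{k/2}$ of each other for $k/2$ steps on either side. Lemma 3.3(c) and (3.5) then give $\Theta\ge1-C_\delta e^{-ck}$ on this event.

The exchange keeps the pasts and swaps the futures. Let the truncation $n$ tend to infinity. For every $\mathcal F_0$-measurable $\psi$ with $|\psi|\le1$, the expectation of $\psi(x)(G(x)-G(x'))$ is then at most $C\delta+C_\delta e^{-ck}$. This proves (5.1). ∎

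*Proof of Theorem 1.3.* Let $f$ be as in Section 4, with top $\{y_s\le\alpha L\}$ and bottom $\{y_s\ge\beta L\}$. Fix one scatterer modulo $\mathbb Z^d$. Let $U_L(r)$ be the value of $a_s$ on its translates with $\eta=rL$, interpolated linearly. Put
$$\chi_L=L\big(f-U_L(\eta/L)\big),\qquad\xi_L=L\nabla f.$$
By Theorems 1.2 and 2.1 and Lemma 4.1, the functions $U_L$, $\chi_L$ and $\xi_L$ are bounded in $H^1$, $L^{4/3}(\nu_L)$ and $L^2(\nu_L)$ respectively. Take weak limits $U,\chi,\xi$ along a subsequence. Then $U_L\to U$ uniformly, $U(\alpha)=0$, $U(\beta)=1$, and
$$\xi=U'(r)\Delta+\nabla\chi.$$
By Lemma 5.1 and (2.2), $\xi(r,\cdot)$ is a martingale difference under $\nu$ for almost every $r\in(\alpha,\beta)$.

*Identification of the limits.* If $\chi\in L^1(\nu)$ depends on the past and $\nabla\chi$ is a martingale difference, then the martingale $\chi\circ T^n$ converges. Its stationary increments must vanish, so $\chi$ is constant by ergodicity. Since $U'\not\equiv0$, there is thus exactly one martingale difference of the form $\xi_0=\Delta+\nabla\chi_0$ with such a $\chi_0$. It is in $L^2(\nu)$, we have $\xi=U'\xi_0$, and $\chi-U'\chi_0$ depends only on $r$.

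Put $D=\nu\big((\chi_0\circ T+\Delta/2)\Delta\big)$. Let $\Psi$ be a primitive of the identity function truncated at $\pm N$. Then $\nu(\Psi'(\chi_0)\xi_0)=0$ and $\nu(\nabla\Psi(\chi_0))=0$. Subtracting and letting $N\to\infty$ gives $2\nu(\chi_0\Delta)=\nu((\nabla\chi_0)^2)$. Hence $\nu(\xi_0^2)=2D$.

Apply (4.1) with $b=U_L(\eta/L)$ and a smooth function $\phi(\eta/L)$ that rises from $0$ to $1$ inside $(\alpha,\beta)$. Since $\nu(\Delta)=0$, we obtain
$$\lim\nu_L(\xi_L^2)=2D\int_\alpha^\beta U'\phi'\,r^{(d-1)/2}\,dr.$$
The left side is positive by Theorem 1.2 and does not depend on $\phi$. So $D>0$ and $U(r)=I(\alpha,r)/I(\alpha,\beta)$. The right side now equals $\bar\nu(\xi^2)$. The limits do not depend on the subsequence, and for every test function $G$,
$$\nu_L\big((\xi_L-G)^2\big)\to\bar\nu\big((U'\xi_0-G)^2\big).\tag{5.2}$$

*The process at collision times.* By invariance, the law of $x_k$ on $\{k<\tau\}$ is at most $C\nu_L$ for every $k$. By (5.2), $\xi_L^2$ is uniformly integrable and is approximated in $L^1$ by squares of test functions. Average such a square over blocks of fixed large length and apply the ergodic theorem for $\nu$. For fixed $t_0$, uniformly in $k\le t_0L^2$, this gives
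$$\sum_{j<k\wedge\tau}\nabla f(x_j)^2=\frac{2D}{L^2}\sum_{j<k\wedge\tau}U'\big(\eta(x_j)/L\big)^2+o(1),$$
with the error tending to zero in $L^1$. The largest jump tends to zero in $L^2$. Hence the martingales $f(x_{\lfloor L^2t\rfloor\wedge\tau})$ are tight, with continuous limits and convergent quadratic variations [11, Chapter VI].

Fix $\varepsilon>0$. The probability that $|\chi_L(x_k)|>\varepsilon L$ at some multiple $k<\tau\wedge t_0L^2$ of $\lfloor\varepsilon L\rfloor$ is $O_\varepsilon(L^{-1/3})$. Between these times, $\eta/L$ moves by $O(\varepsilon)$ and the martingale moves by $o(1)$ in probability. Thus $f(x_k)-U(\eta(x_k)/L)\to0$ in probability, uniformly in $k\le\tau\wedge t_0L^2$.

Every limit $Y$ of $\eta(x_{\lfloor L^2t\rfloor\wedge\tau})/L$ therefore makes $U(Y)$ a continuous martingale in $[0,1]$, with quadratic variation $2D\int U'(Y)^2\,dt$ until absorption. This identifies $Y$ as the stopped diffusion with generator $D\big(\partial_y^2+\frac{d-1}{2y}\partial_y\big)$.

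*The natural time scale.* A flight lasts for its length divided by $(1+o(1))\sqrt{2gy}$. Let $\bar l$ be the mean flight length without gravity. Words determine states by Lemma 3.1(a), so the same block averaging applies to flight lengths. Before stopping, the time of collision number $\lfloor L^2t\rfloor$, divided by $L^{3/2}$, thus converges jointly with $Y$ to $\int_0^t\bar l\,(2gY_{t'})^{-1/2}\,dt'$. The integrand is bounded above and below. Inverting this time change proves the theorem with $\sigma^2=D\sqrt{2g}/\bar l$. ∎

## References

[1] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[2] S. Aubry, R. S. MacKay, C. Baesens, Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel–Kontorova models, Physica D 56 (1992).

[3] P. Bálint, I. P. Tóth, Exponential decay of correlations in multi-dimensional dispersing billiards, Ann. Henri Poincaré 9 (2008).

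[4] S. Bolotin, D. Treschev, Hill's formula, Russian Math. Surveys 65 (2010).

[5] K. Burdzy, D. Rizzolo, A random flight process associated to a Lorentz gas with variable density in a gravitational field, arXiv:1310.7312.

[6] N. Chernov, D. Dolgopyat, The Galton board: limit theorems and recurrence, J. Amer. Math. Soc. 22 (2009), 821–858.

[7] C. P. Dettmann, Diffusion in the Lorentz gas, Commun. Theor. Phys. 62 (2014), 521–540.

[8] P. Eslami, An explicit three-dimensional dispersing billiard with finite horizon, arXiv:2611.25175.

[9] Explicit examples of dispersing billiards on the torus with finite horizon and no corner points, arXiv:2612.15017.

[10] M. I. Gordin, The central limit theorem for stationary processes, Soviet Math. Dokl. 10 (1969).

[11] J. Jacod, A. N. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003.

[12] C. Liverani, M. Wojtkowski, Ergodicity in Hamiltonian systems, Dynamics Reported 4 (1995).

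[13] K. Ravishankar, L. Triolo, Diffusive limit of the Lorentz model with a uniform field starting from the Markov approximation, Markov Process. Related Fields 5 (1999).

[14] Ya. G. Sinai, N. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, Russian Math. Surveys 42 (1987).

[15] Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987).
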